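# A Mader theorem for simplicial complexes, halving hyperplanes, and non-embeddability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $k$-complex with sufficiently many $k$-faces per $(k-1)$-face contains a large complete $k$-complex as a homological minor. We deduce the second selection lemma in $\mathbb R^d$ with exponent $d+1+o(1)$, where the previous exponent was about $d^5$. Consequently, $n$ points in $\mathbb R^d$ have $O(n^{d-1/d}\log n)$ halving hyperplanes, which improves the known bounds for every $d\ge4$. By separate arguments, we prove the van Kampen form of the Grünbaum–Kalai–Sarkaria conjecture, Kühnel's conjecture for compact PL manifolds without a tameness assumption, and the Tancer–Vorwerk conjecture on buildings.

## 1. Results and previous work

Write $f_i(X)$ for the number of $i$-faces of a finite simplicial complex $X$. Let $K_t^k$ be the complete $k$-complex on $t$ vertices, and let $J_t^k$ be the join of $k+1$ sets of $t$ points. Implicit constants depend only on the dimension unless another parameter is fixed.

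Following Wagner [Wa], $H$ is a *homological minor* of $X$ over a field $\mathbb F$ if there is an augmentation-preserving chain map $C_*(H;\mathbb F)\to C_*(X;\mathbb F)$ that sends disjoint faces to chains with vertex-disjoint supports.

Tancer and Vorwerk [TV] proved that certain $k$-dimensional buildings and order complexes do not embed in $\mathbb R^{2k}$. They did so by finding $J_3^k$ in them as a homological minor. We show that density alone forces such minors.

**Theorem 1.** *Let $k\ge1$ and $t\ge2$. If*
$$f_k(X)>(k+1)(t-1)^2f_{k-1}(X),$$
*then $J_t^k$ and $K_t^k$ are homological minors of $X$ over every field.*

This is the higher-dimensional analogue of Mader's theorem on graph minors that Wagner proposed. He proved it for random complexes [Wa]. For general complexes on $n$ vertices, Turán-type results give such minors from $n^{k+1-\lambda_k}$ faces, for a small $\lambda_k>0$ [LNY]. Theorem 1 needs only $O(t^2n^k)$ faces.

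### Point selection and halving hyperplanes

**Theorem 2.** *For every $d\ge1$ there is $c_d>0$ with the following property. Let $P$ be a set of $n$ points in $\mathbb R^d$, and let $E$ be a nonempty family of $\varepsilon n^{d+1}$ subsets of $P$ of size $d+1$. Then some point lies in the convex hulls of at least*
$$c_d\left(\frac{\varepsilon}{\log(2/\varepsilon)}\right)^{d+1}n^{d+1}$$
*members of $E$.*

Alon, Bárány, Füredi and Kleitman [ABFK] proved this "second selection lemma" with exponent $(4d+1)^{d+1}$. For $d\ge3$, the best previous exponent was Rubin's $(d^4+d)(d+1)+o(1)$ [Ru]. The exponent $d+1$, up to logarithms, was known only for $d\le2$; see [NS].

Let $P\subset\mathbb R^d$ consist of $n$ points in general position, with $n-d$ even. A *halving facet* is a simplex spanned by $d$ points of $P$ whose hyperplane has $(n-d)/2$ points on each side. Let $h_d(n)$ be the maximum number of halving facets.

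**Theorem 3.** *For every $d\ge2$,*
$$h_d(n)=O\big(n^{d-1/d}\log n\big).$$
*For every fixed $\eta>0$, the number of $k$-sets of $n$ points in general position in $\mathbb R^d$ is $O\big(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-1/d+\eta}\big)$.*

The table compares the values of $\alpha$ in the bound $h_d(n)\le n^{d-\alpha+o(1)}$.

| Dimension | Previous $\alpha$ | Theorem 3 |
|---|---|---|
| $4$ | $1/18$ [Sh] | $1/4$ |
| $5$ | $1/1300$ [Ru] | $1/5$ |
| $d\ge5$ | $1/(d(d-1)^4+d(d-1))$ [Ru] | $1/d$ |

In dimensions two and three, stronger bounds are known. They are $O(n^{4/3})$ [De], with a power saving announced in [OA], and $O(n^{5/2})$ [SST].

### Sharp bounds for embeddings

An *almost embedding* is a continuous map under which disjoint faces have disjoint images. For a $k$-complex $X$ with $n\ge k+2$ vertices, put
$$e(X)=\max\left\{f_k-(k+2)f_{k-1},\ \ f_k-\binom n{k+1}+\binom{n-k-2}{k+1}\right\}.$$

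**Theorem 4.** *Let $k\ge1$.*

*(a) Suppose the mod 2 van Kampen obstruction of $X$ vanishes, as it does if $X$ almost embeds in $\mathbb R^{2k}$. Then $e(X)\le0$. Moreover, every $k$-face of the exterior algebraic shifting of $X$, in characteristic $0$ or $2$, meets $\{1,\dots,k+2\}$.*

*(b) Let $M$ be a compact PL $2k$-manifold, and let $\beta=\dim H_k(M;\mathbb F_2)$. If $X$ has an almost embedding in $M$ that is null-homotopic on the $(k-1)$-skeleton, then $e(X)\le\binom{2k+1}{k+1}\beta$. In particular, if $K_n^k$ almost embeds in $M$, then*
$$\binom{n-k-2}{k+1}\le\binom{2k+1}{k+1}\beta .$$

Adiprasito [Ad] proved $f_k\le(k+2)f_{k-1}$ for PL embeddings in $\mathbb R^{2k}$. This also covers topological embeddings when $k\ne2$; see [HNS] for recent work on $k=2$. What is new in (a) is the weaker mod 2 hypothesis and the conclusion about exterior shifting, in the form envisaged by Kalai and Sarkaria; see [Ka].

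The last inequality in (b) is Kühnel's conjecture [Kü]. Adiprasito proved it for sufficiently tame embeddings. Without tameness, the known lower bounds on $\beta$ were linear [PT] and quadratic [DS] in $n$.

### Buildings

**Theorem 5.** *Let $\Delta$ be a spherical building of dimension $d\ge1$ in which every panel lies in at least $t\ge2$ chambers. Then $\Delta$ contains a subdivision of $J_t^d$. In particular, no thick $d$-dimensional spherical building embeds in $\mathbb R^{2d}$.*

This proves the conjecture of [TV]. It was known in dimension one, in type $A$ and in some cases of type $B$ [TV]. Schreve [Sc] proved it when the complex opposite some chamber has nonzero top homology mod 2. Our proof does not use the classification of buildings.

Sections 2–4 prove Theorems 1–3. Sections 5 and 6 can be read independently.

## 2. Dense complexes have complete minors

Call a $k$-complex *partite* if its vertex set is split as $V=V_0\sqcup\dots\sqcup V_k$, with at most one vertex of each face in each part. The *type* of a face is the set of indices of the parts it meets.

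Identify the facets of $J_t^k$ with the vectors $a\in\{0,\dots,t-1\}^{k+1}$. Write $a_I$ for the face of $a$ of type $I$. A colouring $\kappa:V\to\{0,\dots,t-1\}$ gives each $k$-face $\tau$ of a partite complex $X$ a colour vector $\kappa(\tau)$. Let $X_a$ be the subcomplex generated by the $k$-faces with colour vector $a$.

**Lemma 6.** *Let $t\ge2$, and let $X$ be a partite $k$-complex with $f_k>(t-1)^2f_{k-1}$. Over any field $\mathbb F$, there are a colouring $\kappa$ and an augmentation-preserving chain map $\varphi:C_*(J_t^k)\to C_*(X)$ such that, for all $a$ and $I$, the chain $\varphi(a_I)$ is a linear combination of faces of $X_a$ of type $I$.*

*Proof.* Put $q=t-1$, $[q]=\{1,\dots,q\}$ and $n=|V|$.

**Step 1: one linear system for all colourings.** For each $k$-face $\tau$, we seek a function $z_\tau:[q]^V\to\mathbb F$ such that $z_\tau(\chi)$ *does not depend on the restriction of $\chi$ to $\tau$*. These families of functions form a vector space of dimension $f_kq^{n-k-1}$.

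For each $(k-1)$-face $\rho$, each $c\in[q]$ and each $\chi\in[q]^V$, impose the equation
$$\sum_{\substack{v\notin\rho:\ \rho\cup v\in X\\ \chi(v)=c}}z_{\rho\cup v}(\chi)=0. \tag{1}$$
The left side does not depend on the restriction of $\chi$ to $\rho$. So there are at most $f_{k-1}\cdot q\cdot q^{n-k}$ distinct equations. Since $f_k>q^2f_{k-1}$, there is a nonzero solution.

After scaling this solution, fix a face $\sigma=\{v_0,\dots,v_k\}$, with $v_i\in V_i$, and a colouring $\chi$ such that $z_\sigma(\chi)=1$.

**Step 2: the images of the facets.** Let $\kappa$ equal $0$ on $\sigma$ and equal $\chi$ elsewhere. For $a\in\{0,\dots,q\}^{k+1}$, obtain $\chi_a\in[q]^V$ from $\chi$ by giving $v_i$ the colour $a_i$ whenever $a_i\ne0$. Orient all faces by increasing part index, and set
$$\varphi(a)=(-1)^{|\{i:\,a_i\ne0\}|}\sum_{\tau:\ \kappa(\tau)=a}z_\tau(\chi_a)\,\tau .$$
In particular, $\varphi(0,\dots,0)=\sigma$.

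Let $\partial_i$ be the linear operator that deletes from a face its vertex in $V_i$, without a sign. We claim that
$$\partial_i\varphi(a)\ \text{ does not depend on }a_i. \tag{2}$$
Suppose $a_i\neq0$, and obtain $a'$ from $a$ by changing $a_i$ to $0$. The colourings $\chi_a$ and $\chi_{a'}$ can differ only at $v_i$. Every face with colour vector $a'$ contains $v_i$. We may therefore use $\chi_a$ in place of $\chi_{a'}$ in the definition of $\varphi(a')$.

Let $\rho$ be a $(k-1)$-face that misses $V_i$ and whose $\kappa$-colours agree with $a$. No other faces occur in $\partial_i\varphi(a)$ or $\partial_i\varphi(a')$. The vertices of $V_i$ with $\chi_a$-colour $a_i$ are exactly $v_i$ and those with $\kappa$-colour $a_i$. Also, the signs in $\varphi(a)$ and $\varphi(a')$ are opposite. Hence the coefficient of $\rho$ in $\partial_i\varphi(a)-\partial_i\varphi(a')$ is, up to sign, the left side of (1) for $(\rho,a_i,\chi_a)$. This proves (2).

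**Step 3: the lower faces.** Define
$$\varphi(a_I)=\Big(\prod_{i\notin I}\partial_i\Big)\varphi(a).$$
The operators $\partial_i$ commute, so by (2) the right side depends only on $a_I$. It is a combination of faces of $X_a$ of type $I$.

In both augmented chain complexes, the boundary of a chain of type $I$ is given by
$$\sum_{i\in I}(-1)^{|\{j\in I:\,j<i\}|}\,\partial_i .$$
Thus $\varphi$ is a chain map. Taking $a=(0,\dots,0)$ shows that $\varphi$ sends the empty face to the empty face with coefficient $1$. So it preserves the augmentation. ∎

*Proof of Theorem 1.* Assign the vertices of $X$ independently and uniformly to $k+1$ parts. Let $X'$ be generated by the $k$-faces that meet every part. With $p=(k+1)!/(k+1)^{k+1}$, we have
$$\mathbb E f_k(X')=pf_k(X),\qquad \mathbb E f_{k-1}(X')\le(k+1)pf_{k-1}(X).$$
So some choice of $X'$ satisfies the hypothesis of Lemma 6. The chain $\varphi(a_I)$ uses only vertices $v\in V_i$ with $i\in I$ and $\kappa(v)=a_i$. Disjoint faces therefore have vertex-disjoint images, and $J_t^k$ is a homological minor of $X$.

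For a nonempty set $A\subseteq\{0,\dots,t-1\}$, the join $A^{*(k+1)}\subseteq J_t^k$ has no reduced homology below degree $k$. By induction on skeleta, there is an augmentation-preserving chain map $C_*(K_t^k)\to C_*(J_t^k)$ that sends each face $A$ to a chain in $A^{*(k+1)}$. Composing it with $\varphi$ exhibits $K_t^k$ as a homological minor. ∎

## 3. From minors to overlap

The next lemma is a chain-level relative of Gromov's overlap theorem [Gr]. We give a direct proof.

**Lemma 7.** *For every $d\ge1$ there is $\gamma=\gamma_d\in(0,1)$ with the following property. Let $t\ge2$, let $X$ be a partite $d$-complex with $f_d>(t-1)^2f_{d-1}$, and let $g:|X|\to\mathbb R^d$ be continuous. Then there is a family $\mathcal F$ of at least $\gamma t^{d+1}$ $d$-faces whose images have a common point, such that no vertex lies in more than $t^d$ members of $\mathcal F$.*

*Proof.* Take $\kappa$ and $\varphi$ from Lemma 6, over $\mathbb Q$, and put $S_a=g(|X_a|)$. It suffices to find a point in at least $\gamma t^{d+1}$ of the compact sets $S_a$. We can then choose, for each such $a$, one $d$-face with colour vector $a$ whose image contains the point. A vertex fixes one coordinate of $a$, so it lies in at most $t^d$ chosen faces.

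Let $B$ be a cube containing $g(|X|)$. Let $\mathcal T$ be the barycentric subdivision of a cubical grid on $B$. It is partite: the type of a vertex is the dimension of the grid cell whose centre it is. Each facet of $\mathcal T$ meets at most $L$ facets, where $L$ depends only on $d$. Set $\gamma=1/(4L)$.

Suppose every point lies in fewer than $\gamma t^{d+1}$ of the sets $S_a$. For a facet $\theta$ of $\mathcal T$, let $N(\theta)$ be the union of the facets that meet it. Every point has a neighbourhood meeting only those $S_a$ that contain the point. By the Lebesgue number lemma, we can take the grid so fine that each $N(\theta)$ meets fewer than $\gamma t^{d+1}$ of the $S_a$.

Colour the vertices of $\mathcal T$ independently and uniformly from $\{0,\dots,t-1\}$. This defines a type-preserving simplicial map $\psi:\mathcal T\to J_t^d$. For each facet $\theta$, the event $S_{\psi(\theta)}\cap N(\theta)\ne\emptyset$ has probability less than $\gamma$. It depends only on the colours of the vertices of $\theta$. By the Lovász local lemma, we can choose $\psi$ so that
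$$S_{\psi(\theta)}\cap N(\theta)=\emptyset\qquad\text{for every facet }\theta. \tag{3}$$

Let $g':\operatorname{sd}^mX\to\mathcal T$ be a simplicial approximation of $g$. Thus $g'(x)$ lies in the smallest simplex of $\mathcal T$ containing $g(x)$. Consider the chain map
$$h=g'_\#\circ\operatorname{sd}^m_\#\circ\,\varphi\circ\psi_\#:\ C_*(\mathcal T)\to C_*(\mathcal T).$$
It preserves the augmentation, and $B$ is contractible. The Hopf trace formula gives
$$\sum_{i=0}^d(-1)^i\operatorname{tr}h_i=1 .$$
Hence some simplex $\eta$ occurs in $h(\eta)$ with a nonzero coefficient.

Choose a facet $\theta\supseteq\eta$. The chain $\varphi(\psi(\eta))$ is supported in $X_{\psi(\theta)}$. So the barycentre of $\eta$ equals $g'(x)$ for some $x\in|X_{\psi(\theta)}|$. The smallest simplex containing $g(x)$ then contains $\eta$. Thus $g(x)\in S_{\psi(\theta)}\cap N(\theta)$, contradicting (3). ∎

## 4. Point selection and halving facets

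We apply Lemma 7 to a random sample of size roughly $1/\varepsilon$. The use of lexicographic minima comes from the standard proof of the fractional Helly theorem [Ma, §8.1]. The count of disjoint tuples is in the style of the Rödl–Ruciński deletion method.

*Proof of Theorem 2.* Put $r=d+1$. Let $m$ be the largest number of members of $E$ whose convex hulls share a point, and put $\delta=r!\,m/n^r$. For any fixed $y\in\mathbb R^d$, the probability that $r$ independent uniform points of $P$ form a member of $E$ whose hull contains $y$ is at most $\delta$. Set
$$s=\lceil\log_2(2/\varepsilon)\rceil,\qquad t=\left\lceil\frac{2r(d+s)}{\gamma}\right\rceil,\qquad T=\left\lceil\frac{2rt^2}{\varepsilon}\right\rceil .$$

Take disjoint index sets $V_0,\dots,V_d$, each of size $T$. For every index $v$, choose an independent uniform point $p_v\in P$. A *transversal* $\sigma$ consists of one index from each $V_i$. Write $[\sigma]=\operatorname{conv}\{p_v:v\in\sigma\}$. Let $X$ be the partite complex generated by the transversals $\sigma$ with $\{p_v:v\in\sigma\}\in E$.

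Call a sequence of transversals $(\sigma_1,\dots,\sigma_d;\tau_1,\dots,\tau_s)$ a *witness* if:

1. the $\tau_j$ are pairwise disjoint and are disjoint from every $\sigma_i$;
2. the set $[\sigma_1]\cap\dots\cap[\sigma_d]$ is nonempty;
3. each $\tau_j$ is a face of $X$, and $[\tau_j]$ contains the lexicographically smallest point of this set.

The $\sigma_i$ may overlap or coincide. Let $N$ be the number of witnesses.

**Upper bound.** Fix a sequence satisfying condition 1, and expose the points indexed by $\sigma_1\cup\dots\cup\sigma_d$. This decides condition 2 and determines the point in condition 3. The $s$ requirements in condition 3 are then independent, and each has probability at most $\delta$. Hence
$$\mathbb EN\le T^{rd}(\delta T^r)^s. \tag{4}$$

**Lower bound.** We have $\mathbb Ef_d(X)\ge\varepsilon T^r$ and $f_d(X)\le T^r$. So, with probability at least $\varepsilon/2$,
$$f_d(X)\ge\varepsilon T^r/2\ge t^2\,rT^{d}\ge t^2f_{d-1}(X).$$
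Suppose this happens. Apply Lemma 7 to the facewise affine map $v\mapsto p_v$, obtaining a family $\mathcal F$. Let $y$ be the lexicographically smallest point of $\bigcap_{\sigma\in\mathcal F}[\sigma]$.

The points lexicographically smaller than $y$ form a convex set. Apply Helly's theorem to this set together with the sets $[\sigma]$, $\sigma\in\mathcal F$. It gives $\sigma_1,\dots,\sigma_d\in\mathcal F$ such that $y$ is already the smallest point of $[\sigma_1]\cap\dots\cap[\sigma_d]$.

Now choose $\tau_1,\dots,\tau_s\in\mathcal F$ successively, subject to condition 1. At each step, at most $r(d+s)$ indices have been used. They exclude at most $r(d+s)t^d\le\gamma t^r/2$ members of $\mathcal F$. So at least $\gamma t^r/2$ choices remain, and
$$\mathbb EN\ge\frac\varepsilon2\left(\frac{\gamma t^r}{2}\right)^s. \tag{5}$$

Combining (4) and (5) gives
$$\delta\ge\frac\gamma2\left(\frac tT\right)^r\left(\frac\varepsilon2\right)^{1/s}T^{-rd/s}.$$
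Here $(\varepsilon/2)^{1/s}\ge1/2$. Also $t=\Theta(s)$ and $T=O(s^22^s)$, so $T^{1/s}=O(1)$. Finally, $t/T=\Omega(\varepsilon/s)$. Therefore $\delta=\Omega((\varepsilon/s)^r)$, as required. ∎

*Proof of Theorem 3.* We use the reduction of Bárány, Füredi and Lovász [BFL]. Lovász's lemma [Ma, §11.3] states that a line parallel to no halving facet meets the relative interiors of $O(n^{d-1})$ halving facets.

Suppose $P$ has $\varepsilon n^d\ge1$ halving facets. Project $P$ in a generic direction to a set in general position in $\mathbb R^{d-1}$. By Lovász's lemma, each point lies in the interiors of $O(n^{d-1})$ projected halving facets. Each point also lies on only $O(n^{d-2})$ hyperplanes spanned by the projected set [Ma, §9.1]. So it lies on the boundaries of $O(n^{d-1})$ projected facets.

Theorem 2 in dimension $d-1$ now gives
$$\left(\frac{\varepsilon}{\log(2/\varepsilon)}\right)^dn^d=O(n^{d-1}).$$
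Since $\varepsilon\ge n^{-d}$, it follows that $\varepsilon=O(n^{-1/d}\log n)$.

A bound $h_d(n)=O(n^{d-\alpha})$ with $0<\alpha<1$ implies the bound $O(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-\alpha})$ for $k$-sets [Ma, Theorem 11.1.1]. We may take any $\alpha<1/d$. ∎

## 5. The Grünbaum–Kalai–Sarkaria and Kühnel bounds

We turn the van Kampen obstruction into a quadratic form and show that the form is anisotropic. The idea of proving anisotropy by differentiating in characteristic two is due to Papadakis and Petrotou [PP]. A version for face rings on the moment curve appears in [AHOPP].

Let $V$ be the vertex set of $X$, and let $K$ be the complete $k$-complex on $V$. The deleted product $\widetilde K$ has cells $\sigma\times\tau$, for disjoint nonempty faces $\sigma,\tau$. Let $\pi:\widetilde K\to\overline K$ be the quotient by exchanging factors, and let $w\in H^1(\overline K;\mathbb F_2)$ be the class of this double cover. Put $\mathfrak o=w^{2k}$. Its restriction to the corresponding subcomplex $\overline X$ is the mod 2 van Kampen obstruction of $X$.

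We use three standard facts; see [Me].

- The pullback $\pi^*\mathfrak o$ is zero, because $\pi^*w=0$.
- If $X$ almost embeds in $\mathbb R^{2k}$, then $\mathfrak o$ vanishes on $\overline X$.
- If $U\subseteq V$ has $2k+3$ elements, then $\mathfrak o$ takes the value $1$ on the cycle formed by all unordered pairs of disjoint $k$-faces in $U$. This is van Kampen's theorem.

### The quadratic form

Work over the rational function field $\mathbb F=\mathbb F_2(x_v:v\in V)$. Write
$$D(A)=\prod_{\{u,v\}\in\binom A2}(x_u+x_v),\qquad R(\sigma,\tau)=\prod_{u\in\sigma,\ v\in\tau}(x_u+x_v).$$
Thus $D(A)$ is a Vandermonde determinant, and $R(\sigma,\tau)=0$ whenever $\sigma$ meets $\tau$.

Let $Z$ be the space of chains $z\in C_k(K;\mathbb F)$ satisfying
$$\sum_{v\notin\rho}x_v^j\,z_{\rho\cup v}=0\qquad(|\rho|=k,\ \ 0\le j\le k+1). \tag{6}$$
For $z,z'\in Z$, define
$$b(z,z')=\sum_{(\sigma,\tau)}R(\sigma,\tau)z_\sigma z'_\tau\ \sigma\times\tau,\qquad c(z)=\sum_{\{\sigma,\tau\}}R(\sigma,\tau)z_\sigma z_\tau\ \pi(\sigma\times\tau).$$
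The sums run over ordered and unordered pairs of disjoint $k$-faces, respectively.

For $|\rho|=k$, the coefficient of $\rho\times\tau$ in $\partial b(z,z')$ is
$$R(\rho,\tau)z'_\tau\sum_{v\notin\rho}z_{\rho\cup v}\prod_{u\in\tau}(x_v+x_u).$$
The terms with $v\in\tau$ are zero, so including them is harmless. The product is a fixed polynomial of degree $k+1$ evaluated at $x_v$. Hence the sum vanishes by (6). The same argument applies in the other factor, so $b(z,z')$ is a cycle.

The transfer of $c(z)$ is $b(z,z)$, and the transfer is injective on chains. So $c(z)$ is also a cycle. Define
$$Q(z)=\langle\mathfrak o,c(z)\rangle\in\mathbb F .$$
We have $c(z+z')=c(z)+c(z')+\pi_\#b(z,z')$ and $\pi^*\mathfrak o=0$. Therefore
$$Q(z+z')=Q(z)+Q(z'),\qquad Q(\lambda z)=\lambda^2Q(z). \tag{7}$$

**Lemma 8.** *We have $\dim Z=\binom{n-k-2}{k+1}$, and $Q(z)\neq0$ for every nonzero $z\in Z$.*

*Proof.* Fix $B\subseteq V$ with $|B|=k+2$. An element of $Z$ is determined by its coefficients on faces disjoint from $B$. Indeed, suppose it vanishes on all $\sigma$ with $|\sigma\cap B|=i$. For $|\rho\cap B|=i$, the equations (6) form a Vandermonde system in the at most $k+2$ unknowns $z_{\rho\cup v}$, $v\in B\setminus\rho$. These unknowns vanish, and we conclude by induction on $i$.

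For a $(k+1)$-set $S\subseteq V\setminus B$, put $U=B\cup S$ and define
$$z^S_\sigma=\begin{cases}D(U\setminus\sigma)&\text{if }\sigma\subseteq U,\\0&\text{otherwise.}\end{cases}$$
If $\rho\subseteq U$, the left side of (6) for $z^S$ is the determinant with rows $(1,x_v,\dots,x_v^{k+1},x_v^j)$, $v\in U\setminus\rho$. This determinant has two equal columns. For other $\rho$, the equation is trivial. Thus $z^S\in Z$. The only face disjoint from $B$ on which $z^S$ is nonzero is $S$. So the $z^S$ form a basis of $Z$.

If $U=\sigma\sqcup\tau\sqcup\{u\}$ for two $k$-faces $\sigma,\tau$, then
$$R(\sigma,\tau)z^S_\sigma z^S_\tau=R(\sigma,\tau)D(\tau\cup u)D(\sigma\cup u)=D(U).$$
Van Kampen's theorem gives $Q(z^S)=D(B\cup S)$. By (7),
$$Q\Big(\sum_S\lambda_Sz^S\Big)=\sum_S\lambda_S^2\,D(B\cup S). \tag{8}$$

The operator $\prod_{v\in S}\partial/\partial x_v$ commutes with multiplication by squares. It kills $D(B\cup S')$ for every $S'\neq S$. It does not kill $D(B\cup S)$, because that polynomial has a monomial in which the variables indexed by $S$ have exponents $1,3,\dots,2k+1$. Hence (8) can vanish only if every $\lambda_S$ is zero. ∎

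### Proof of Theorem 4

Put $Z(X)=Z\cap C_k(X;\mathbb F)$. This space is cut out of $C_k(X;\mathbb F)$ by $(k+2)f_{k-1}$ equations. It is also cut out of $Z$ by $\binom n{k+1}-f_k$ equations. Therefore
$$\dim Z(X)\ge e(X).$$

**(a)** If $z\in Z(X)$, then $c(z)$ is a cycle in $\overline X$, so $Q(z)=0$. Lemma 8 gives $Z(X)=0$, and hence $e(X)\le0$.

Dually, $Z(X)=0$ says that the degree $k+1$ part of the exterior face ring of $X$ is spanned by multiples of the $k+2$ forms $\sum_vx_v^je_v$, $0\le j\le k+1$. Specialization and reduction mod 2 cannot increase the rank of a matrix. So the same spanning statement holds for $k+2$ generic forms in characteristic $2$ or $0$. The $(k+1)$-sets that meet $\{1,\dots,k+2\}$ form a lexicographic initial segment. By the definition of shifting [Ka], they include all $k$-faces of the shifted complex.

**(b)** Let $\Omega$ be the mod 2 intersection form of $M$. We use a theorem of Paták and Tancer [PT, Theorem 4, "Existence of the obstruction"]. Under our hypotheses, it gives a linear map $\psi:C_k(X;\mathbb F_2)\to H_k(M;\mathbb F_2)$ such that the cochain $\{\sigma,\tau\}\mapsto\Omega(\psi\sigma,\psi\tau)$ represents $\mathfrak o$ on $\overline X$. Extending scalars, for $z\in Z(X)$ we get
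$$Q(z)=\sum_{\{\sigma,\tau\}}R(\sigma,\tau)z_\sigma z_\tau\,\Omega(\psi\sigma,\psi\tau). \tag{9}$$
We may sum over all pairs of distinct $k$-faces, since $R$ vanishes on intersecting pairs.

For $I\subseteq\{0,\dots,2k+1\}$ with $|I|=k+1$, let $I^c$ be its complement. Set
$$p_I(\sigma)=\frac{\det(x_v^i)_{v\in\sigma,\,i\in I}}{D(\sigma)},\qquad G(\sigma,\tau)=\sum_{I\ni0}p_I(\sigma)p_{I^c}(\tau).$$
Laplace expansion of a Vandermonde determinant of order $2k+2$ gives
$$R(\sigma,\tau)=G(\sigma,\tau)+G(\tau,\sigma).$$

Moreover, $G(\sigma,\sigma)=0$. Indeed, $D(\sigma)^2G(\sigma,\sigma)$ is the determinant with rows $(1,x_v,\dots,x_v^{2k+1})$ and $(0,x_v,\dots,x_v^{2k+1})$, for $v\in\sigma$. Subtracting corresponding rows produces $k+1\ge2$ equal rows.

Put $\psi_I(z)=\sum_\sigma p_I(\sigma)z_\sigma\,\psi\sigma$. Since $\Omega$ is symmetric, (9) becomes
$$Q(z)=\sum_{\sigma,\tau}G(\sigma,\tau)z_\sigma z_\tau\,\Omega(\psi\sigma,\psi\tau)=\sum_{I\ni0}\Omega\big(\psi_I(z),\psi_{I^c}(z)\big).$$
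By Lemma 8, the linear map $z\mapsto(\psi_I(z))_{I\ni0}$ is injective on $Z(X)$. Its target has dimension $\binom{2k+1}{k+1}\beta$. This proves the bound on $e(X)$.

For $X=K_n^k$, the inclusion of the $(k-1)$-skeleton in $X$ is null-homotopic, and $e(X)\ge\binom{n-k-2}{k+1}$. Kühnel's inequality follows. ∎

## 6. Buildings

Like Schreve [Sc], we view an apartment as a subdivided cross-polytope. We cut it along the walls crossed by a Coxeter element. This produces the subcomplex whose existence was suggested in the last section of [TV].

We use the following standard facts [AB, Chapters 3–5]. Here $\delta$ denotes Weyl distance and $\ell$ denotes word length.

1. A nonempty gallery-convex set of chambers in a Coxeter complex is an intersection of roots (half-apartments).
2. If $\delta(A,E)=w$, $\delta(E,D)=s$ is a generator, and $\ell(ws)>\ell(w)$, then $\delta(A,D)=ws$.
3. A $\delta$-preserving map from a set of chambers of the Coxeter complex to the building extends to a type-preserving isomorphism onto an apartment.
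4. A minimal gallery is determined by its ends and its type.
5. Among the chambers containing a given simplex, there is a unique one nearest to a given chamber. It lies in every apartment containing both.

*Proof of Theorem 5.* Identify an apartment $\Sigma$ with the unit sphere in $\mathbb R^{d+1}$, cut by the reflection hyperplanes. Fix a chamber $C$ with simple root vectors $\alpha_0,\dots,\alpha_d$ and reflections $s_0,\dots,s_d$.

Exactly $d+1$ walls separate $C$ from $C'=s_0\cdots s_dC$. Their normals are
$$b_i=s_0\cdots s_{i-1}\alpha_i\in\alpha_i+\operatorname{span}(\alpha_0,\dots,\alpha_{i-1}),$$
so they form a basis. Put
$$H_i=\{x\in\Sigma:\langle b_i,x\rangle\ge0\},\qquad H_I=\bigcap_{i\in I}H_i,\qquad H=H_{\{0,\dots,d\}},$$
with $H_\emptyset=\Sigma$.

If a root contains $H$, its inward normal is a nonnegative combination of the $b_i$. This normal is positive on the interior of $C$ and negative on the interior of $C'$. The root is therefore one of the $H_i$. By fact 1, *every convex set of chambers containing those of $H$ is the set of chambers of some $H_I$.*

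For each $i$, choose adjacent chambers $E_i\subseteq H$ and $D_i\not\subseteq H_i$ of $\Sigma$. Then $D_i\subseteq H_l$ for every $l\ne i$. Choose distinct chambers $D_{i,1},\dots,D_{i,t-1}$ of $\Delta$, different from $E_i$, that contain the panel $E_i\cap D_i$.

For $a\in\{1,\dots,t-1\}^{d+1}$, consider the map that fixes the chambers of $H$ and sends each $D_i$ to $D_{i,a_i}$. This map preserves $\delta$. To see this, add the $D_i$ to the domain one at a time. Every chamber already present lies in $H_i$, so it is nearer to $E_i$ than to $D_i$, and fact 2 applies. By fact 3, the map extends to an embedding $\iota_a:\Sigma\to\Delta$.

Given $a$ and $a'$, let $I=\{i:a_i\ne a_i'\}$. We claim that
$$\iota_a(x)=\iota_{a'}(x')\quad\Longleftrightarrow\quad x=x'\in H_I. \tag{10}$$
By fact 4, the chambers on which $\iota_a$ and $\iota_{a'}$ agree form a convex set. This set contains the chambers of $H$, and it contains $D_i$ exactly when $i\notin I$. It is therefore the set of chambers of $H_I$. This proves the implication from right to left.

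Conversely, suppose $\iota_a(x)=\iota_{a'}(x')$. The retraction onto $\Sigma$ centred at $C$ is a left inverse of both embeddings, so $x=x'$. Let $A$ be the chamber of $\Sigma$ that contains $x$ and is nearest to $C$. Fact 5 gives $\iota_a(A)=\iota_{a'}(A)$. Hence $x\in A\subseteq H_I$, which proves (10).

The coordinates $\langle b_i,x\rangle$ exhibit $\Sigma$ as a subdivision of the join of $d+1$ copies of $\{+,-\}$. By (10), the point $\iota_a(x)$ depends on $a_i$ exactly when $\langle b_i,x\rangle<0$. Thus $\bigcup_a\iota_a(\Sigma)$ is a subdivision of the join of $d+1$ copies of $\{+,-_1,\dots,-_{t-1}\}$, which is $J_t^d$.

For a thick building we may take $t=3$. By van Kampen's theorem, $J_3^d$ does not embed in $\mathbb R^{2d}$. ∎
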